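# Soergel's conjecture for real reductive groups

Claude

*Autonomous unpublished manuscript*

**Abstract.** We prove that the category of Harish-Chandra modules with a fixed generalized infinitesimal character is equivalent to the category of nilpotent modules over the equivariant Ext algebra of the corresponding perverse sheaves on the space of Langlands parameters. This holds for every real form of a connected reductive group and every infinitesimal character. The proof shows that a Lusztig–Vogan module has only one categorification of highest weight type. As applications, we obtain extension full subcategories at every infinitesimal character and disprove the Alexandru conjectures.

## 1. Introduction

Coulembier and Mazorchuk [CM] were motivated by the Alexandru conjectures [Ga], which predict that Harish-Chandra modules have the homological structure of category $\mathcal O$. The deepest description of that structure identifies a block of $\mathcal O$ with modules over an Ext algebra of perverse sheaves [S1, BGS]. Soergel [S3] conjectured such a description for all real groups. We prove his conjecture and then settle the Alexandru conjectures.

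Let $G_{\mathbb R}$ be a real form of a connected complex reductive group $G$, with Harish-Chandra pair $(\mathfrak g,K)$. Let $\mathcal M_\lambda$ be the category of finite length $(\mathfrak g,K)$-modules with generalized infinitesimal character $\lambda$.

Let $X_\lambda$ be the geometric parameter space of Adams, Barbasch and Vogan [ABV], and represent $G_{\mathbb R}$ by a strong real form in their sense. The local Langlands correspondence attaches to each simple $L\in\mathcal M_\lambda$ a simple perverse sheaf $IC(L)$ on $X_\lambda$. These sheaves are equivariant for a finite cover $\check G'$ of the dual group, and for the dual group itself if the form is pure. Put
$$\mathcal L=\bigoplus_L IC(L),\qquad \mathsf E_\lambda=\operatorname{Ext}^\bullet_{\check G'}(\mathcal L,\mathcal L).$$

**Theorem A (Soergel's conjecture).** *For every $G_{\mathbb R}$ and every $\lambda$, the category $\mathcal M_\lambda$ is equivalent to the category of finite-dimensional right $\mathsf E_\lambda$-modules on which $\mathsf E_\lambda^{>0}$ acts nilpotently. The equivalence takes $L$ to the simple module attached to $IC(L)$.*

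Sheaves belonging to different strong real forms have no extensions between them. Summing over forms therefore gives the statement for the full extension algebra of $X_\lambda$. We do not address formality of the underlying dg algebra.

**Previous results.** The equality of multiplicities predicted by Theorem A is Vogan duality [V2, ABV]. Soergel treated complex groups and some basic examples [S1, S3]. The best previous result is due to Bezrukavnikov and Vilonen [BV], who proved the conjecture for quasi-split semisimple groups at regular integral infinitesimal character. Ionov and Yun [IY] gave a second proof of that case and left general real forms open.

Theorem A removes all three restrictions: quasi-splitness, regularity and integrality. It follows from a uniqueness theorem for categorifications, Theorem B in §2.

A subcategory is *extension full* if its inclusion induces isomorphisms on all Ext groups. An *initial segment* is a Serre subcategory which, together with a simple $L$, contains each simple $L'$ with $\operatorname{Ext}^1(L,L')\ne0$ and $\operatorname{pd}L'=\operatorname{pd}L-1$. The weak Alexandru conjecture [Ga, (1.6)] says that initial segments of $\mathcal M_\rho$ are extension full for connected semisimple groups with finite centre. Fuser proved it for $Spin(n,1)$, $SU(n,1)$ and $SL(3,\mathbb R)$ (see [Ga]), and [CM] proves it for complex groups.

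**Theorem C.**

(a) *For every $\lambda$ and every invariant open $U\subset X_\lambda$, the simple modules with parameter in $U$ generate an extension full Serre subcategory of $\mathcal M_\lambda$.*

(b) *The weak Alexandru conjecture, and hence the strong one, fails for $Sp(2n,\mathbb R)$ for every $n\ge2$.*

**Method.** The quasi-split proofs embed both sides in sheaves on a block variety. We instead compare the two sides directly, as module categories over Soergel bimodules. Their Hom spaces are lattices determined in codimension at most one, an idea used in [AJS] and [IY]. We show that each codimension one lattice is determined up to a sign, and that the obstruction to gluing vanishes. The last step is modelled on the Knapp–Stein theory of the R-group. The classification of real forms is not used.

## 2. Blocks and their categorifications

### 2.1. Lusztig–Vogan combinatorics

Sections 2–5 use the language of the dual group. Let $\mathsf G$ be connected reductive. Let $\mathsf K\subset\mathsf G$ be the preimage of the fixed group of an involution $\theta$ of a quotient of $\mathsf G$ by a finite central subgroup. Write $\mathcal B$ for the flag variety, $V$ for the abstract Cartan algebra, $\Phi\subset V^*$ for the roots, and $(W,S)$ for the Weyl group. For $J\subset S$, let $\pi_J:\mathcal B\to\mathcal B_J$ be the projection to the partial flag variety.

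A *parameter* $\gamma=(O,\xi)$ is a $\mathsf K$-orbit on $\mathcal B$ with an irreducible equivariant local system. Point stabilizers have abelian component groups, so $\xi$ has rank one. Put $\ell(\gamma)=\dim O$.

The orbit defines an involution $\theta_\gamma$ of $V$, whose fixed space we call $V_\gamma$. A root is *imaginary* if $\theta_\gamma$ fixes it, *real* if $\theta_\gamma$ negates it, and *complex* otherwise. The real roots are those vanishing on $V_\gamma$.

We use the following standard facts from [LV] and [ABV, Chs. 16–17].

First, the stalks and costalks of $IC_\gamma$ lie in degrees of one parity. Let $d_{\delta\gamma}$ be the total multiplicity of the local system $\delta$ in the stalks, or equivalently the costalks. Then $d_{\gamma\gamma}=1$, and otherwise $d_{\delta\gamma}\neq0$ implies $\ell(\delta)<\ell(\gamma)$.

Second, $W$ acts on parameters by the cross action, and $\theta_{w\gamma}=w\theta_\gamma w^{-1}$. For each $s\in S$ the parameters fall into *$s$-strings*. The operator $b_s=\pi_s^*\pi_{s*}$ acts on classes of local systems extended by zero as follows.

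| Type | Members | Root $\alpha_s$ | Action |
|---|---|---|---|
| c | $\gamma$ | imaginary | $b_s\gamma=2\gamma$ |
| n | $\eta$ | real | $b_s\eta=0$ |
| C | $\gamma,\ \eta=s\gamma$ | complex, $\theta_\gamma\alpha_s>0>\theta_\eta\alpha_s$ | $b_s\gamma=b_s\eta=\gamma+\eta$ |
| I | $\gamma,\ s\gamma,\ \eta$ | imaginary for $\gamma$, real for $\eta$ | $b_s\gamma=\gamma+s\gamma+\eta,\quad b_s\eta=0$ |
| II | $\gamma,\ \eta,\ s\eta$ | imaginary for $\gamma$, real for $\eta$ | $b_s\gamma=2\gamma+\eta+s\eta,\quad b_s\eta=\eta-s\eta$ |

The reflection $s$ fixes the members not shown as moved. In types C, I and II we have $\ell(\eta)=\ell(\gamma)+1$. The shorter members are called *lower* and the longer ones *upper*. The member of a type c string also counts as lower. In type I the two lower members lie on different orbits. In type n the local system has monodromy $-1$ along the fibres of $\pi_s$.

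By the decomposition theorem, $\pi_s^*\pi_{s*}IC_\gamma$ is a sum of shifts of $IC_\delta$ with $\delta$ upper or of type c. If $\gamma$ is lower, every upper member of its string occurs.

A *block* is a class for the equivalence relation generated by strings. A *source* is a parameter which is not upper in any string.

**Lemma 2.1.**

(a) *If $\gamma$ is a source, its real roots form a standard subsystem $\Phi_I$, the involution $\theta_\gamma$ preserves $\Phi^+\setminus\Phi_I$, and $d_{\delta\gamma}=0$ for $\delta\ne\gamma$.*

(b) *If $\Phi_J$ is imaginary for a parameter $\gamma$, there is $\delta$ with $d_{\gamma\delta}=1$ such that $IC_\delta$ is a shifted pullback from $\mathcal B_J$.*

*Proof.* (a) Let $I$ index the real simple roots. They have type n. The involution sends every other simple root into $\Phi^+\setminus\Phi_I$, which gives the first two claims. Thus $\pi_I(O)$ consists of $\theta$-stable parabolics and is closed.

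An orbit in $\pi_I^{-1}\pi_I(O)$ is open there exactly when no $\pi_s$, $s\in I$, has finite fibres on it [RS]. In particular $O$ is open there. The cone of $j_!\xi\to j_*\xi$ is killed by every $\pi_{s*}$, $s\in I$. If it were nonzero, choose a largest orbit in its support and an $s\in I$ for which $\pi_s$ has finite fibres on that orbit. Those fibres meet the support in finite nonempty sets, so the direct image would be nonzero. Hence the cone vanishes.

(b) Let $y\in O$, and let $H\subset \mathsf K$ stabilize $\pi_J(y)$. It has an open orbit on the fibre, so $\pi_0(H)$ is a quotient of the component group of a point stabilizer and is abelian.

Since $\Phi_J$ is imaginary, $y$ determines a $\theta$-stable Borel subgroup of a $\theta$-stable Levi subgroup of type $J$. So $H^0y$ is a flag variety and is simply connected. Hence $\pi_0(\mathsf K_y)\to\pi_0(H)$ is injective. Extend $\xi$ to a character of $\pi_0(H)$ and pull back the corresponding IC sheaf. ∎

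### 2.2. Soergel bimodules

Let $R$ and $R_\gamma$ be the rings of formal functions at $0$ on $V$ and $V_\gamma$. Let $\mathfrak m\subset R$ be the maximal ideal and $F_\gamma=\operatorname{Frac}R_\gamma$.

Let $\mathcal S$ be the category of Soergel bimodules over $R$. It is generated by the $B_s=R\otimes_{R^s}R$ under tensor products, sums and summands, and it contains $B_J=R\otimes_{R^{W_J}}R$. We omit tensor signs and write $B_{\underline w}$ for the product along a word. Let $R_w$ denote $R$ with its right action twisted by $w$.

With $\alpha=\alpha_s$, there are bimodule maps
$$m_s:B_s\to R,\quad f\otimes g\mapsto fg,\qquad\qquad p_s:B_s\to R_s,\quad f\otimes g\mapsto f\,s(g),$$
$$i_s:R\to B_s,\quad 1\mapsto\tfrac12(\alpha\otimes1+1\otimes\alpha).$$
They satisfy $m_si_s=\alpha$ and $p_si_s=0$. The bimodule $B_s$ is self-dual, with
$$\operatorname{ev}=\alpha^{-1}(m_s\otimes m_s-p_s\otimes p_s),\qquad (p_s\otimes p_s)\operatorname{coev}=\alpha. \tag{1}$$

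### 2.3. The uniqueness theorem

**Definition.** A *categorification* of a block $\Gamma$ consists of:

- the category $\mathcal C$ of finitely generated modules over a module-finite $R$-algebra;
- a labelling $Q_\gamma$, $\gamma\in\Gamma$, of its indecomposable projectives, and quotients $Q_\gamma\twoheadrightarrow\Delta_\gamma$;
- a linear monoidal action of $\mathcal S$ on $\mathcal C$, in which $\operatorname{End}(R)=R$ acts by the given $R$-structure.

We require:

**(A1)** $\Delta_\gamma$ is a free $R_\gamma$-module, and $\operatorname{Hom}(Q_\delta,\Delta_\gamma)$ has rank $d_{\gamma\delta}$.

**(A2)** $Q_\gamma$ has a filtration by the $\Delta_\delta$ (a *$\Delta$-flag*) with multiplicities $d_{\delta\gamma}$.

**(A3)** On the Grothendieck group of projectives, with basis $[\Delta_\gamma]$, the bimodule $B_s$ acts by $b_s$.

Condition (A3) makes sense because (A2) gives each $\Delta_\gamma$ finite projective dimension.

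**Theorem B.** *Any two categorifications $\mathcal C,\mathcal C'$ of a block are equivalent as $\mathcal S$-module categories. The equivalence can be chosen to take $Q_\gamma$ to $Q'_\gamma$ for every source $\gamma$.*

We record some immediate consequences of the axioms. The functors in the action have both adjoints. They are therefore exact, preserve projectives, and extend to all modules.

Let $L_\gamma$ be the top of $Q_\gamma$. Let $\mathcal C_{\ge n}$ consist of the modules whose simple subquotients $L_\delta$ all have $\ell(\delta)\ge n$. Then $\Delta_\gamma$ is the projective cover of $L_\gamma$ in $\mathcal C_{\ge\ell(\gamma)}$, and $\operatorname{End}\Delta_\gamma=R_\gamma$. So a $\Delta$-flag can be ordered with shorter parameters as submodules, and its factors of equal length split.

For a source, $Q_\gamma=\Delta_\gamma$. By (A3) and induction on $\ell$, every indecomposable projective is a summand of some $B\Delta_\gamma$ with $\gamma$ a source.

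For $a:X''\to BX'$ and $b:X'\to B'X$, put
$$a*b=(Bb)\circ a:X''\to BB'X.$$

## 3. Localization and simple reflections

For a prime $x\subset R$, let $\Phi_x=\Phi\cap x$, with Weyl group $W_x$. This is a parabolic subsystem. Let $\mathcal S_x$ be the category of Soergel bimodules for $\Phi_x^+$ over the localization $R_x$.

Call $u\in W$ *$x$-admissible* if $u\Phi_x^+\subset\Phi^+$. Every coset $uW_x$ has one such element, and some admissible element takes $\Phi_x$ to a standard subsystem.

If $\alpha_s\notin x$, then $(m_s,p_s)$ identifies $B_s\otimes_RR_x$ with $(R\oplus R_s)\otimes_R R_x$. Otherwise $B_s\otimes_RR_x$ is a generator of $\mathcal S_x$. By induction,
$$B\otimes_RR_x\cong\bigoplus_{u\ x\text{-admissible}}R_uB^u,\qquad B^u\in\mathcal S_x, \tag{2}$$
with no morphisms between terms having different $u$. Each $R_uB'$ with $B'\in\mathcal S_x$ is a summand of such a localization: use a reduced word for $u$, and conjugate $\Phi_x$ to a standard subsystem.

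Hom commutes with localization. Hence these summands and their morphisms act, compatibly with tensor products, on *$x$-local* modules, meaning those on which $R\setminus x$ acts invertibly. In particular $R_u$ is an equivalence from $x$-local to $ux$-local modules.

Put $D_\gamma=\Delta_\gamma\otimes_{R_\gamma} F_\gamma$ and $C_sX=\operatorname{coker}(i_s:X\to B_sX)$. If $\alpha_s\notin x$, then $p_s$ identifies $(C_sX)_{sx}$ with $R_sX_x$.

**Lemma 3.1.** *We have $B_s\mathcal C_{\ge n+1}\subset\mathcal C_{\ge n}$, and $B_s\Delta_\eta=0$ in type n. Let $\gamma$ be lower in its $s$-string and put $\alpha=\alpha_s$.*

(a) *$B_s\Delta_\gamma$ has a $\Delta$-flag with the factors given by $b_s\gamma$.*

(b) *$\operatorname{Hom}(\Delta_{s\gamma},C_s\Delta_\gamma)$ is free of rank one over $R_{s\gamma}$. A generator $\tau_{\gamma,s}$ is an isomorphism in types c and C. In types I and II it becomes one after inverting $\alpha$.*

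(c) *View $\tau_{\gamma,s}$ as a map $D_{s\gamma}\to R_sD_\gamma$. Up to a unit of $R_\gamma$, the product $\tau_{s\gamma,s}*\tau_{\gamma,s}$ is $1$ in type c and $\alpha^2$ in types I and II.*

*Proof.* The first sentence follows from $\operatorname{Hom}(Q,B_sX)=\operatorname{Hom}(B_sQ,X)$ and the table.

(a) Let $\Sigma$ be the union of the string of $\gamma$ and all $s$-strings containing a parameter longer than $\gamma$. If $\delta\notin\Sigma$, then by (A3) $B_sQ_\delta$ is a sum of $Q_\zeta$ with $\zeta\notin\Sigma$. Hence $B_s$ preserves the Serre subcategory $\mathcal C_\Sigma$ defined by $\Sigma$.

It follows that $Y=B_s\Delta_\gamma$ is projective in $\mathcal C_\Sigma$. Such projectives have $\Delta$-flags, obtained by truncating those in (A2). The multiplicities are given by (A3).

(b) The factors of length $\ell(\gamma)$ form a direct sum $Y'\subset Y$, and $Y/Y'$ is the direct sum of the others. In types I and II, $\alpha$ kills $Y/Y'$. So it suffices to show that $i_s$ belongs to a basis of $M=\operatorname{Hom}(\Delta_\gamma,Y)$.

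There are two actions of $R_\gamma$ on $M$: the left one through the domain, and the right one through $\Delta_\gamma$ inside $Y$. Both are free, the second because $M\cong\operatorname{Hom}(Y,\Delta_\gamma)$. In types c and II the two actions on $M/Ri_s$ differ by $s$. So in those types $i_s$ belongs to a left basis exactly when it belongs to a right basis.

In types C, I and II, $Q_\gamma$ is not a summand of any $B_sQ$, so $B_sL_\gamma=0$. Every composite $\Delta_\gamma\to B_sX\to\Delta_\gamma$ therefore lies in $\mathfrak mR_\gamma$. Since $m_si_s=\alpha\notin\mathfrak m^2R_\gamma$, we get $i_s\notin\mathfrak mM$.

In type c we have $Y\cong\Delta_\gamma^2$, so $B_sL_\gamma\ne0$. Since $B_si_s$ is split injective, $i_s$ is nonzero on $L_\gamma$. Thus $i_s\notin M\mathfrak m$.

(c) Consider the composition pairing between $\operatorname{Hom}(\Delta_{s\gamma},Y)$ and $\operatorname{Hom}(Y,\Delta_{s\gamma})$. Let $H$ be its matrix, of size $r=1$ in type I and $r=2$ in types c and II.

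In type c, $H$ is invertible. In types I and II its entries lie in $\mathfrak mR_\gamma$. Moreover, multiplication by $\alpha$ maps $Y$ into $Y'$, so $HH'=\alpha\cdot\mathrm{id}$ for some matrix $H'$. Hence $\det H$ is a unit times $\alpha^r$.

By adjunction the pairing is $(a,b)\mapsto\operatorname{ev}\circ(a*b)$. In type I, (1) gives $H=-\tau_{\gamma,s}*\tau_{s\gamma,s}/\alpha$. In types c and II take the basis $i_s,g$, where $g$ lifts $\tau=\tau_{\gamma,s}$, and put $a=m_sg$. Then
$$H=\begin{pmatrix}\alpha&a\\ a&(a^2-\tau*\tau)/\alpha\end{pmatrix},\qquad \det H=-\tau*\tau .$$
The claim follows. ∎

In type C we define the reverse map $\tau_{s\gamma,s}:D_\gamma\to R_sD_{s\gamma}$ by
$$\tau_{s\gamma,s}*\tau_{\gamma,s}=\alpha_s. \tag{3}$$

Applying Lemma 3.1(b) along a reduced word gives the *transport isomorphisms*
$$R_u\Delta_{\gamma,x}\cong\Delta_{u\gamma,ux}\qquad(u\ x\text{-admissible}). \tag{4}$$
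Indeed, both sides vanish unless $x$ lies on $V_\gamma$. If it does, no step of the word crosses a real root. Downward steps of type C follow from upward ones because $R_sR_s=R$.

## 4. The lattices

### 4.1. The generic point

For sources $\gamma,\gamma'$, put
$$A_{\gamma'\gamma}(B)=\operatorname{Hom}(\Delta_{\gamma'},B\Delta_\gamma)=\operatorname{Hom}(B^\vee\Delta_{\gamma'},\Delta_\gamma).$$
This is a free right $R_\gamma$-module. The functors $A_{\gamma'\gamma}$ with their product $*$ determine $\mathcal C$ and its action. Indeed,
$$\operatorname{Hom}(B'\Delta_{\gamma'},B\Delta_\gamma)=A_{\gamma'\gamma}(B'^\vee B),$$
composition is given by $*$ and evaluation, and these objects generate the projectives.

Let $\mathcal G$ be the groupoid whose objects are the sources. An arrow $w:\gamma\to\gamma'$ is an element of $W$ with $w\gamma=\gamma'$ that keeps the positive real roots of $\gamma$ positive. By (4),
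$$T_w=\operatorname{Hom}(D_{\gamma'},R_wD_\gamma)$$
is a line over $F_\gamma$, and its nonzero elements are isomorphisms.

At the generic point $x_\gamma$ of $V_\gamma$, a product of $B_s$'s splits into bimodules $R_w$ and bimodules ending in some $B_s$ with $s\in I$. The latter kill $D_\gamma$.

Let $N_w(B)$ be the multiplicity space of $R_w$ in $B\otimes R_{x_\gamma}$. Explicitly, it is the space of localized maps $\beta:R_w\to B$, modulo those for which no composite $R_w\xrightarrow{\beta}B\to R_w$ is invertible. It does not depend on $\mathcal C$. Lemma 2.1(a) and (4) give
$$A_{\gamma'\gamma}(B)\otimes F_\gamma=\bigoplus_{w:\gamma\to\gamma'}N_w(B)\otimes T_w. \tag{5}$$
This is natural in $B$. The product on the right comes from tensor products of bimodule maps and the products $T_{w'}\times T_w\to T_{w'w}$.

Let $T_w^\circ\subset T_w$ be the reflexive hull of the span of all composites $p\circ a$, with $a\in A_{\gamma'\gamma}(B)$ and $p:B\to R_w$. The span is finitely generated because $\mathcal S$ has finitely many indecomposables. Since $R_\gamma$ is factorial, $T_w^\circ$ is free of rank one.

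### 4.2. Codimension one

Call $(\delta,x)$ a *local source* if:

- $\delta$ is $W$-conjugate to a source;
- $x$ is a height one prime of $R_\delta$;
- $\theta_\delta$ permutes the non-real roots in $\Phi_x^+$.

Such a $\delta$ is carried to a source by an $x$-admissible element. To see this, make downward steps of type C for as long as possible. These are admissible by the third condition. For the resulting $\eta$, transport from a source shows that $B_sD_\eta=0$ for every real simple root. In types I and II we would have $\operatorname{Hom}(B_sQ,D_\eta)\neq0$ for some projective $Q$. So these roots have type n, and $\eta$ is a source.

Consequently $\Delta_{\delta,x}$ is projective among $x$-local modules. The real roots are generated by a set $I$ of simple roots of $\Phi_x^+$, and the corresponding $B_s$ kill $\Delta_{\delta,x}$.

Let $\mathfrak o=R_{\delta,x}$, with uniformizer $\nu$. Let $W_x^I$ be the set of minimal representatives of $W_x/W_I$, and let $t$ be its longest element. Fix a reduced word $\underline t$ in the simple reflections of $W_x$. For a second local source $(\delta',x)$, put
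$$A(B)=\operatorname{Hom}(\Delta_{\delta',x},B\Delta_{\delta,x}),\qquad B\in\mathcal S_x .$$
By transport, (5) and the definition of $T^\circ$ apply to these functors.

**Proposition 4.1.**

(a) *For $z\in W_x^I$, the pair $(z\delta,x)$ is a local source exactly when $z\in\{1,t\}$.*

(b) *As a functor on $\mathcal S_x$, $A$ is generated by the following elements: $\mathrm{id}\in A(R_x)$ if $\delta'=\delta$, and one element $g\in A(B_{\underline t})$ if $t\ne1$ and $\delta'=t\delta$. One can take any $g$ for which $p_{\underline t}\,g$ generates $T_t^\circ$. The kernel of $p_{\underline t}$ on $A(B_{\underline t})$ lies in the subfunctor generated by $\mathrm{id}$, and is zero if $\delta'\neq\delta$.*

(c) *$T^\circ_{t^{-1}}*T_t^\circ=\nu^k\mathfrak o$, where $k$ is independent of $\mathcal C$. If $\Phi_x$ has no imaginary root, then $k$ is the length of $\underline t$.*

Here $p_{\underline t}$ is the tensor product of the maps $p_s$.

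*Proof.* The case $t=1$ is immediate. Otherwise transport so that $\Phi_x=\Phi_J$ is standard.

*Step 1: the shape of a reduced word.* Let $v$ be the sum of the coroots of $\Phi_J^+\setminus\Phi_I$. It is dominant for $\Phi_J$, with stabilizer $W_I$. Since $x$ has height one, $v$ spans the $\theta_\delta$-fixed part of the span of the coroots of $\Phi_J$.

For any reduced word $t=s_m\cdots s_1$, put $\delta_i=s_i\cdots s_1\delta$ and $v_i=s_i\cdots s_1v$. Then $\alpha_i(v_{i-1})>0$, and
$$\theta_{\delta_{i-1}}\alpha_i^\vee=c_iv_{i-1}-\alpha_i^\vee\quad\text{with }c_i>0 .$$
This coroot is positive exactly when $v_{i-1}$ lies in the cone spanned by the positive coroots. Each step subtracts a positive multiple of a simple coroot, so the sequence never re-enters that cone. An imaginary step leaves it.

The path $(\delta_i)$ therefore consists of upward steps of type C, then at most one imaginary step, then downward steps of type C.

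The roots $\beta_i=s_1\cdots s_{i-1}\alpha_i$ enumerate $\Phi_J^+\setminus\Phi_I$. Step $i$ is downward exactly when $\theta_\delta\beta_i=\beta_j$ with $j<i$. So the numbers of upward and downward steps agree, and
$$\ell(\delta_i)>\ell(\delta)=\ell(t\delta)\qquad(0<i<m).$$
Each intermediate $\delta_i$ is upper in a type C string for some $s\in J$, so it is not a local source. Every $z\in W_J^I$ occurs along some reduced word for $t$. Finally $\theta_{t\delta}$ is the conjugate of $\theta_\delta$ by the longest element of $W_J$, so $t\delta$ is a local source. This proves (a).

*Step 2: the leading coefficient.* Put $X_i=C_{s_i}\cdots C_{s_1}\Delta_\delta$. By Lemma 3.1, $X_i\cong\Delta_{\delta_i}$ along the upward part, and $X_i\in\mathcal C_{\ge\ell(\delta_i)}$ throughout.

We claim that $\operatorname{Hom}(\Delta_{\delta_i},X_i)$ is free of rank one, with generator generically equal to
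$$\tau_{\delta_{i-1},s_i}*\cdots*\tau_{\delta_0,s_1}. \tag{6}$$
For the upward and imaginary steps this is Lemma 3.1(b). For a downward step from $s\eta$ to $\eta$, let $X\in\mathcal C_{\ge\ell(\eta)+1}$. Since $\operatorname{Hom}(\Delta_\eta,X)=0$, projectivity in $\mathcal C_{\ge\ell(\eta)}$ and adjunction give
$$\operatorname{Hom}(\Delta_{s\eta},X)=\operatorname{Hom}(B_s\Delta_\eta,X)=\operatorname{Hom}(\Delta_\eta,B_sX)=\operatorname{Hom}(\Delta_\eta,C_sX).$$
By (1) and (3), this isomorphism is generically $f\mapsto\tau_{s\eta,s}*f$. The claim follows.

*Step 3: generation.* If $\delta'\notin\{\delta,t\delta\}$, then $A=0$ by (a), (5) and torsion-freeness. So assume otherwise. In particular $\ell(\delta')=\ell(\delta)$.

Choose a reduced word $\underline z$ for each $z\in W_J$. By the classification of Soergel bimodules, a product of $r$ generators is a sum of summands of those $B_{\underline z}$ with at most $r$ letters. If $z\notin W_J^I$, choose its word to end in $I$. Then $A(B_{\underline z})=0$.

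For $z=s_i\cdots s_1\in W_J^I$, consider the quotient of $A(B_{\underline z})$ by the images of the words with one letter deleted, under the maps $i_s$. By projectivity it is $\operatorname{Hom}(\Delta_{\delta'},X_i)_x$. This vanishes for $0<i<m$ by Step 1.

For $i=m$ and $\delta'=t\delta$, Step 2 shows that the quotient is free of rank one and embeds in $T_t$ by $p_{\underline t}$. For $i=m$ and $\delta'=\delta\ne t\delta$, it vanishes. Indeed, if the last step is imaginary, this follows from the flag in Lemma 3.1. In general, move the downward steps one at a time to the first argument as in Step 2. Starting from $\delta$, they either meet a real root, which gives zero, or form the upward part of a path as in Step 1. In the latter case they end at a parameter of the same length as, but different from, the one reached from $t\delta$. Lemma 3.1 again gives zero.

Induction on the number of letters proves the generation statement. Since $\operatorname{Hom}(B_{\underline t},R_t)$ is generated by $p_{\underline t}$ and $\operatorname{Hom}(R,R_t)=0$, the element $p_{\underline t}\,g$ generates $T_t^\circ$. This proves (b).

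For (c), multiply (6) by the corresponding expression for the reversed path. By (3), each complex step contributes $1$ to $k$. By Lemma 3.1(c), an imaginary step contributes $0$ or $2$ according to its type. ∎

### 4.3. Residues

Suppose that $t\ne1$ and $\delta'=t\delta=\delta$. Then $t$ acts on $V_\delta$ as the reflection in the hyperplane $x$. Take $\nu$ to be a non-real root in $\Phi_x$.

Let $N^\circ(B)\subset N_1(B)$ be the $\mathfrak o$-lattice spanned by the bimodule maps $R_x\to B$. It is independent of $\mathcal C$ and is the subfunctor generated by $\mathrm{id}$.

Write $g=g_1+g_t$ according to (5). The component $g_t$ is determined by $p_{\underline t}\,g$. The left and right actions of $\nu$ agree on $g_1$ and are opposite on $g_t$. Hence $2\nu g_1=\nu g+g\nu$ lies in $A(B_{\underline t})$, and so in $N^\circ(B_{\underline t})$ by Proposition 4.1(b).

Define
$$\operatorname{res}(g)=\nu g_1 \bmod \nu N^\circ(B_{\underline t}).$$
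The lattice $A$ is determined by $g_t$ and $\operatorname{res}(g)$. Call $t$ *essential* if $\operatorname{res}(g)\ne0$.

**Proposition 4.2.**

(a) *Suppose $t\neq 1$ and $t\delta=\delta$, and let $g,g'$ be generators as above in two categorifications. If $(p_{\underline t}g)*(p_{\underline t}g)=(p_{\underline t}g')*(p_{\underline t}g')$ in $F_\delta$, then $\operatorname{res}(g')=\pm\operatorname{res}(g)$.*

(b) *If $t\ne1$ and $\Phi_x$ has no imaginary root, then $t\delta=\delta$ and $t$ is essential.*

*Proof.* (a) Put $B=B_{\underline t}$ and $\bar N=N^\circ/\nu N^\circ$. We first show that
$$\bar N(B)\otimes_{\mathfrak o/\nu}\bar N(B)\longrightarrow\bar N(BB) \tag{7}$$
is injective.

Libedinsky and Williamson [LW, Theorem 5.3] describe morphisms modulo those factoring through words ending in $I$. (We use the mirror image of their convention.) In that quotient, maps from $R$ to a product of $B_s$'s are spanned by light leaves. These are indexed by the subexpressions with product $1$ whose partial products stay in $W_x^I$.

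By the recursion giving (2), the same subexpressions count $\dim N_1$. So these light leaves form an $\mathfrak o$-basis of $N^\circ$. By their inductive construction, the tensor product of two of them is a light leaf for the concatenated subexpression. Thus (7) takes a basis to part of a basis.

By Proposition 4.1(b), the first component of any element of $A(BB)$ lies in $\nu^{-1}N^\circ(BB)$. The first component of $g*g$ is $g_1*g_1+g_t*g_t$. The hypothesis gives $g_t*g_t=g'_t*g'_t$. Subtracting and multiplying by $\nu^2$, we get from (7)
$$\operatorname{res}(g)\otimes\operatorname{res}(g)=\operatorname{res}(g')\otimes\operatorname{res}(g').$$
This proves (a).

(b) Otherwise we can choose a generator $g=g_t:P'\to B_{\underline t}P$, where $P=\Delta_{\delta,x}$ and $P'=\Delta_{t\delta,x}$. Let $h:P\to B_{\underline t}^\vee P'$ be a generator for the reversed word.

By (1), the endomorphism $\operatorname{ev}\circ(g*h)$ of $P'$ is the product of the two leading coefficients, divided by one root for each letter of $\underline t$, up to sign. Each of these roots is a uniformizer. By Proposition 4.1(c) the endomorphism is a unit, so $g$ is split injective.

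Write $B_{\underline t}=B_sB'$. The parameter $t\delta$ is lower of type C for $s$. Since $B_s$ is an algebra with unit $i_s$, the map $g$ factors through $i_s:P'\to B_sP'$. By Lemma 3.1 and adjunction, $\operatorname{Hom}(B_sP',P')$ is generated by $m_s$. But $m_si_s=\alpha_s$ is not a unit, a contradiction. ∎

## 5. Proof of Theorem B

We first trivialize a cocycle.

**Lemma 5.1.** *Let $\gamma$ be a source, and let $\Omega\subset\mathcal G(\gamma,\gamma)$ be a subgroup of the Weyl group of the imaginary roots. There are nonzero $e_w\in T_w$, $w\in\Omega$, with $e_w*e_{w'}=e_{ww'}$.*

*Proof.* The imaginary roots form a parabolic subsystem. By (4) we may replace $\gamma$ by a conjugate for which this subsystem is a standard $\Phi_J$. Put $n=|W_J|$. Lemma 2.1(b) and (A3) give an indecomposable projective $Q$ with
$$B_JQ\cong Q^n,\qquad \dim_{F_\gamma}\operatorname{Hom}(Q,D_\gamma)=1.$$

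The bimodule $B_J$ is a coalgebra, with $c(a\otimes b)=a\otimes1\otimes b$. Form its co-Kleisli category: $\operatorname{Hom}_J(X,Y)=\operatorname{Hom}(B_JX,Y)$, with composition $f\cdot g=f\circ B_Jg\circ c$. The algebra map
$$R\otimes_{R^{W_J}}\operatorname{End}_J(Q)\to\operatorname{End}(B_JQ),\qquad r\otimes g\mapsto r\,B_Jg\circ c$$
is bijective. Indeed, adjunction takes the image of $r\otimes g$ to $g\circ\mu_r$. Here $\mu_r(a\otimes b\otimes d)=a\,\partial_J(rb)\otimes d$, and $\partial_J:R\to R^{W_J}$ is the Frobenius trace. As $r$ runs through a basis, the $\mu_r$ give an isomorphism $B_JB_J\cong B_J^n$.

Thus $\operatorname{End}_J(Q)$ modulo its radical is $\operatorname{Mat}_n(\mathbb C)$. The matrix units lift, by completeness. They cut the $n$-dimensional space $\operatorname{Hom}_J(Q,D_\gamma)$ into $F_\gamma$-lines, each a module over
$$\operatorname{End}_J(D_\gamma)=\bigoplus_{w\in W_J}\operatorname{Hom}(R_wD_\gamma,D_\gamma).$$
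Choose a nonzero vector in one such line. For each $w\in\Omega$, a unique element of the $w$-summand fixes it. These elements multiply as the group does. Take $e_w$ to be their inverse maps. ∎

Now let $\mathcal C,\mathcal C'$ be two categorifications.

*Step 1: the comparison groupoid.* For an arrow $w:\gamma\to\gamma'$, let $\mathcal E_w$ be the $R_\gamma^\times$-torsor of isomorphisms $T_w\to T'_w$ taking $T_w^\circ$ onto $T_w'^\circ$. Using $*$, we can multiply isomorphisms of lines. We claim that $\mathcal E_{w'}\mathcal E_w\subset\mathcal E_{w'w}$.

This can be checked at each height one prime $x$. By Proposition 4.1(a), $w$ is $u$ or $ut$ with $u$ admissible, and similarly for $w'$. By transport we can remove the admissible factors. If either remaining factor is $1$, the product of the two lattices is the third lattice. Otherwise the factors are $t^{-1}$ and $t$, and the discrepancy is the same in both categories by Proposition 4.1(c).

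So $\mathcal E$ is a groupoid over $\mathcal G$. A multiplicative section $(\varphi_w)$ identifies the generic algebras (5) of $\mathcal C$ and $\mathcal C'$.

*Step 2: the condition on lattices.* The group $W_\gamma=\mathcal G(\gamma,\gamma)$ acts faithfully on $V_\gamma$, because the pointwise stabilizer of $V_\gamma$ in $W$ is $W_I$. Each reflection in $W_\gamma$ is the element $t$ of §4.2 for its mirror $x$.

Call an involution $\varphi\in\mathcal E_t$ *good* if $(\mathrm{id},\varphi)$ identifies the local lattices $A$ and $A'$ at $(\gamma,x)$. By Proposition 4.2(a), at least one of $\pm\varphi$ is good. Exactly one is good if $t$ is essential, and both are good otherwise.

Goodness is preserved by conjugation in $\mathcal E$. Indeed, multiplying the conjugating element by $\varphi$ if necessary, we may assume that it lies over an $x$-admissible $u$. It then matches transport isomorphisms (4) in the two categories. Likewise, essential reflections are closed under conjugation.

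Suppose a section takes every essential reflection to a good involution. Then it identifies the lattices $A_{\gamma'\gamma}(B)$. As these are free, it suffices to check at height one primes, and there on each summand of (2).

A summand involves at most the two arrows $u,ut$. If only one occurs, Proposition 4.1(b) shows that the summand is determined by the corresponding $T^\circ$. If both occur, the summand is the product of $T^\circ_u$ with the local lattice at $(\gamma,x)$, and goodness applies.

It is enough to construct such a section on $W_\gamma$ for one object in each component of $\mathcal G$. Lifting one arrow from $\gamma$ to each other object then extends it, and goodness persists by conjugation invariance.

*Step 3: essential reflections.* We have $R_\gamma^\times=\mathbb C^\times\times(1+\mathfrak mR_\gamma)$, and the second factor is uniquely divisible. So $\mathcal E(\gamma,\gamma)$ contains a central extension $\widetilde W$ of $W_\gamma$ by $\mathbb C^\times$. Each essential reflection $t$ has a unique good involutive lift $\tilde t\in\widetilde W$.

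Let $W^0$ be the normal subgroup generated by the essential reflections. The set of lifts $\tilde t$ is invariant under conjugation. Each braid relation says that a certain conjugate of one simple reflection is another, so the lifts satisfy the Coxeter relations. They define a section over $W^0$ whose image is normal in $\widetilde W$.

Write $W_\gamma=W^0\rtimes\Omega$, where $\Omega$ stabilizes a chamber of $W^0$. It remains to split $\widetilde W$ over $\Omega$.

*Step 4: the complement.* Let $w\in\Omega$. It fixes a vector $v_1$ in the open chamber. By Proposition 4.2(b), every root hyperplane of $V_\gamma$ through $v_1$ is the kernel of an imaginary root.

Let $W^1$ be generated by the reflections in these imaginary roots. For some $w_1\in W^1$, the element $w_1w$ stabilizes a chamber of $W^1$, and so fixes a vector $v_2$ in it. For small $\epsilon>0$, only real roots vanish on $v_1+\epsilon v_2$. Hence $w_1w\in W_I$. It also preserves $\Phi_I^+$, so $w_1w=1$.

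Thus Lemma 5.1 applies to $\Omega$ in both categories. The class of $\widetilde W|_\Omega$ therefore vanishes in $H^2(\Omega,F_\gamma^\times)$.

The map $H^2(\Omega,\mathbb C^\times)\to H^2(\Omega,F_\gamma^\times)$ is injective. Indeed, $\mathbb C^\times$ is a direct factor of $R_\gamma^\times$, and $F_\gamma^\times/R_\gamma^\times$ is a permutation module, so its $H^1$ vanishes. Hence $\widetilde W$ splits over $\Omega$.

We obtain an isomorphism of the algebras $A$, natural in $B$. By §4.1 this proves Theorem B. ∎

## 6. Proof of Theorem A

### 6.1. The geometric categorification

For a block $\Gamma$, put $\mathcal L=\bigoplus_{\gamma\in\Gamma} IC_\gamma$, with each summand shifted into even degrees. The shifts do not change the ungraded Ext algebra. Set
$$h(\mathcal F)=\operatorname{Ext}^\bullet_{\mathsf K}(\mathcal L,\mathcal F)\otimes_{\mathbb C[V]}R.$$
Then $h(\mathcal L)$ is a module-finite $R$-algebra. Its finite length modules are the nilpotent modules of the Ext algebra. Put $Q_\gamma=h(IC_\gamma)$ and $\Delta_\gamma=h(j_*\xi)$.

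Equivariant cohomology identifies semisimple complexes in the Hecke category monoidally with Soergel bimodules [S3, BY]. Convolution therefore defines an action of $\mathcal S$, in which $B_J$ acts by $\pi_J^*\pi_{J*}$.

On an orbit, $\operatorname{Ext}^\bullet_{\mathsf K}(\xi,\xi')$ is $\mathbb C[V_\gamma]$, in even degrees, if $\xi=\xi'$, and is zero otherwise. By parity, the stalk and costalk complexes are sums of even shifts of local systems. The long exact sequences of the orbit filtration therefore break into short exact sequences. This gives (A1) and (A2), and shows that different blocks have no extensions between them. Taking Euler characteristics gives (A3).

### 6.2. The representation-theoretic categorification

Let $\lambda$ be regular and dominant. By [ABV, Ch. 6], $X_\lambda$ is a disjoint union of spaces $\check G'\times_{\mathsf K}\mathcal B$ as in §2. Here $V=\mathfrak h^*$, and $W$ is the integral Weyl group. Identify $R$ with the completion of $Z(\mathfrak g)$ at $\lambda$. The parameters of $G_{\mathbb R}$ form a union of blocks.

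Write $M_\gamma$ for the standard module with Langlands quotient $L_\gamma$. We use these known results.

**(V)** $[M_\delta:L_\gamma]=d_{\delta\gamma}$. Wall-crossing acts on the basis $[M_\gamma]$ by the transpose of $b_s$. The space $V_\gamma$ is dual to the split part of the Cartan subalgebra attached to $M_\gamma$. See [V2] and [ABV, Theorem 1.24 and Chs. 15–17].

**(L)** The parameters of $G_{\mathbb R}$ on one orbit form an L-packet. They are conjugate under the cross action of the imaginary Weyl group of $G_{\mathbb R}$. See [ABV, AdC].

**(S)** Projective functors on $\mathfrak g$-modules with generalized infinitesimal character $\lambda$ embed fully faithfully and monoidally in $R$-bimodules. Translation onto and back from the $J$-walls goes to $B_J$. See [S2] for integral $\lambda$ and [Vu] in general. The embedding is completed Kostant–Whittaker reduction; compare [BF, §2].

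Choose a finite-dimensional $K$-module $\mu$ containing a $K$-type of every simple object of $\mathcal M_\lambda$. By Harish-Chandra's finiteness theorem, $\operatorname{End}(U(\mathfrak g)\otimes_{U(\mathfrak k)}\mu)$ is finite over $Z(\mathfrak g)$. The finite length modules over its completion at $\lambda$ form $\mathcal M_\lambda$. Let $\mathcal C$ be the category of finitely generated modules over this completion. By (S) and passage to limits, $\mathcal S$ acts on $\mathcal C$.

Localization [BB, V1] identifies $\mathcal M_\lambda$ with $K$-equivariant monodromic perverse sheaves on the base affine space of $G$. The strata are affinely embedded. The category on a stratum is the sum, over its parameters $\gamma$, of the categories of finite length $R_\gamma$-modules. Define
$$\Delta_\gamma=\varprojlim_n j_!(R_\gamma/\mathfrak m^n),\qquad \nabla_\gamma=j_*(R_\gamma/\mathfrak m).$$
Since $j_!$ is exact, $\Delta_\gamma$ is free over $R_\gamma$ with special fibre $M_\gamma$. Thus (V) gives (A1). Also $[\nabla_\gamma]=[M_\gamma]$.

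We have
$$\dim\operatorname{Hom}(\Delta_\gamma,\nabla_\delta)=\begin{cases}1&\gamma=\delta,\\0&\gamma\neq\delta,\end{cases}\qquad \operatorname{Ext}^i(\Delta_\gamma,\nabla_\delta)=0\quad(i=1,2). \tag{8}$$
Indeed, these groups are direct limits of the groups for $\Delta_\gamma/\mathfrak m^n$. In degrees at most two, those inject into the Hom groups of the equivariant derived category. By adjunction the latter vanish for $\gamma\neq\delta$. For $\gamma=\delta$ they are $\operatorname{Ext}^i_{R_\gamma}(R_\gamma/\mathfrak m^n,\mathbb C)$, which vanish in the limit for $i>0$.

The usual argument now shows that any $X$ with $\operatorname{Ext}^1(X,\nabla_\delta)=0$ for all $\delta$ has a $\Delta$-flag. We recall it. Order the parameters compatibly with the closures of $K$-orbits, and induct on the last $\gamma$ occurring in $X$. Adjunction shows that $Z=\operatorname{Hom}(\Delta_\gamma,X)$ has $\operatorname{Ext}^1_{R_\gamma}(Z,\mathbb C)=0$, so $Z$ is free.

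Let $X'$, $Y$, $X''$ be the kernel, image and cokernel of $\Delta_\gamma\otimes_{R_\gamma} Z\to X$. Both $X'$ and $X''$ involve only earlier parameters. For earlier $\delta$ we have $\operatorname{Hom}(Y,\nabla_\delta)=0$, so $X''$ inherits the hypothesis and has a flag. By (8), $\operatorname{Ext}^1(Y,\nabla_\delta)=0$. Hence $\operatorname{Hom}(X',\nabla_\delta)=0$ for all earlier $\delta$, and $X'=0$.

In particular $Q_\gamma$ has a flag, with multiplicities $[\nabla_\delta:L_\gamma]=d_{\delta\gamma}$. This is (A2). The bases $[\Delta_\gamma]$ and $[M_\gamma]$ are dual, so (V) gives (A3).

Theorem B now gives the required equivalence for regular $\lambda$, up to the labelling of simple objects.

### 6.3. Matching the Langlands parameters

Suppose the equivalence takes $Q_\gamma$ to $h(IC_{\sigma\gamma})$. The permutation $\sigma$ of the block fixes the sources.

It preserves orbits, by induction on $\ell$. Indeed, if $\eta$ is upper over $\gamma$, then $Q_\eta$ is a summand of $B_sQ_\gamma$. So $\sigma\eta$ lies in the closure of the orbit of $\eta$, and $\sigma$ already permutes the shorter parameters.

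It follows that the equivalence preserves standard objects. So $\sigma$ commutes with the $b_s$. By the table, it preserves types and commutes with the cross action.

Take $\gamma$ in the block on the open orbit, and write $\sigma\gamma=\gamma\otimes\varepsilon$. Each boundary divisor is transverse to the fibres of some $\pi_s$. The monodromy of a parameter around it is $-1$ in type n and $1$ otherwise. So $\varepsilon$ has trivial monodromy around every divisor and extends to $\mathcal B$. As $\mathcal B$ is simply connected, $\varepsilon$ is a character of $\pi_0(\mathsf K)$.

Compose the equivalence with tensoring by $\varepsilon^{-1}$. Now $\sigma$ fixes $\gamma$. By (L), it fixes every parameter of the block on the open orbit. Every other parameter is lower in a string of type C, I or II, and the lower members of a string lie on distinct orbits. Descending induction gives $\sigma=\mathrm{id}$.

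### 6.4. Singular infinitesimal character

Let $\lambda$ be dominant with stabilizer $W_J$. Choose a regular dominant $\lambda'$ differing from $\lambda$ by a character of a maximal torus of $G$. There is a translation functor $\Psi:\mathcal M_{\lambda'}\to\mathcal M_\lambda$, with biadjoint $\Psi^*$, and a smooth proper map $\pi:X_{\lambda'}\to X_\lambda$ induced by $\pi_J$.

By the translation principle [ABV, Chs. 8 and 16], $\Psi L_\gamma=L$ if $IC_\gamma$ is a shift of $\pi^*IC(L)$, and $\Psi L_\gamma=0$ if it is not such a pullback.

Every projective at $\lambda$ is a summand of some $\Psi Q$, and
$$\operatorname{Hom}(\Psi Q,\Psi Q')=\operatorname{Hom}(\Psi^*\Psi Q,Q').$$
The same holds for semisimple complexes, with $\pi_*$ and $\pi^*$. So both singular categories of projectives are idempotent completions of co-Kleisli categories, each for some coalgebra structure on the bimodule $B_J$.

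That structure is unique up to isomorphism. A comultiplication is determined by the image of $1\otimes1$ in $R\otimes_{R^{W_J}}R\otimes_{R^{W_J}}R$. The counit axiom makes this image a unit, and coassociativity makes it a 2-cocycle in the multiplicative Amitsur complex of $R/R^{W_J}$.

All rings in that complex are complete local with residue field $\mathbb C$. After splitting off constants, the logarithm identifies it with the additive Amitsur complex modulo constants. The latter is exact in positive degrees by faithful flatness. Thus an automorphism of $B_J$ makes the comultiplication standard, and the counit is then determined.

The equivalence at $\lambda'$ therefore induces one at $\lambda$. It intertwines $\Psi^*$ with $\pi^*$, so it respects the labels. This proves Theorem A. ∎

## 7. Proof of Theorem C

We work over the completed Ext algebra $E$. By Artin–Rees, Ext groups between finite length modules can be computed among all $E$-modules, and the same holds for quotients of $E$.

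**(a)** Parity holds on every $X_\lambda$, by smooth pullback from the regular case. As in §6.1, restriction to $U$ is surjective on Ext algebras. Its kernel $\mathfrak I$ is filtered by modules $h(j_*\xi)$ with parameters outside $U$.

By induction on orbit dimension, each of these modules has a finite resolution by projectives with parameters outside $U$. Hence $\mathfrak I$ is generated by the corresponding idempotents, and $\operatorname{Ext}^\bullet_E(\mathfrak I,M)=0$ for every $E/\mathfrak I$-module $M$. It follows that $\operatorname{Ext}^{>0}_E(E/\mathfrak I,M)=0$. This is the criterion for extension fullness in [CM, §3].

**(b)** For $Sp(2n,\mathbb R)$ the dual group is $SO_{2n+1}$, and $e^{2\pi i\rho}=1$. The split form is the only pure inner form. Take the component of $X_\rho$ with $\mathsf K=O_{2n}$. (For $n\geq2$ its block does not contain the trivial representation.)

The orbit closures on isotropic flags $F_1\subset\dots\subset F_n$ are
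$$Z_i=\{F_{n-i}\subset\mathbb C^{2n}\},\qquad 0\le i\le n.$$
They are smooth, and each is a divisor in the next. There is one parameter $0$ on $Z_0$. For $i\geq1$ there are two parameters $i^\pm$, given by the characters of $\pi_0(\mathsf K)$. We have $\dim V_0=n$ and $\dim V_i=n-1$ for $i\geq 1$.

For either sign, the Gysin sequences give
$$Q_0=\Delta_0,\qquad 0\to Q_{i-1}\to Q_i\to\Delta_i\to0 .$$
Tensoring with a Koszul complex gives the minimal resolution of $M_i=\Delta_i/\mathfrak m\Delta_i$. It has length $n$. Its last term is $Q_{i-1}$ for $i\ge1$, and $Q_0$ for $i=0$.

For $j>i$ of matching sign, $\operatorname{Hom}(Q_j,\Delta_i)$ is generated by the restriction map, which factors through $Q_{i+1}$. Comparing composition factors gives
$$\operatorname{rad}M_0=M_1^+\oplus M_1^-,\qquad \operatorname{rad}M_i^\pm=M_{i+1}^\pm\quad(1\le i<n).$$
So $L_0$ and $L_1^\pm$ have projective dimension at most $n+1$, and
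$$\operatorname{Ext}^{n+1}(L_i,L_i)=\operatorname{coker}\big(\operatorname{Ext}^n(M_i,L_i)\to\operatorname{Ext}^n(\operatorname{rad}M_i,L_i)\big).$$
For $i=0$ this is the cokernel of a map $\mathbb C\to\mathbb C^2$. For $i=1$ it is the cokernel of $0\to\mathbb C$, since $n\ge2$. Thus
$$\operatorname{pd}L_0=\operatorname{pd}L_1^\pm=n+1 .$$
Moreover, $\operatorname{Ext}^1(L_0,L)\ne0$ only for $L\in\{L_0,L_1^\pm\}$. Hence $L_0$ alone generates an initial segment.

That segment is the category of finite length modules over a quotient of $\operatorname{End}(Q_0)=\mathbb C[[x_1,\dots,x_n]]$. Over such a ring, the residue field has projective dimension at most $n$ or infinite. In $\mathcal M_\rho$, however, the last nonzero self-extension of $L_0$ has degree exactly $n+1$. So the segment is not extension full.

The strong conjecture implies the weak one [Ga, (1.19)], so it fails as well. ∎
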